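\documentclass[12pt,reqno]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{mathtools,amssymb}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{clm}{Claim}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\fc}{\mathfrak c}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\ev}{ev}
\newcommand{\step}[2]{\par\medskip\noindent\textbf{Step #1. #2.}\par\smallskip}

\title[Generic failure of the energy identity]{Generic failure of the energy identity for $\alpha$-harmonic maps on surfaces}
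\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{$\alpha$-harmonic maps; $\alpha$-Yang--Mills--Higgs fields; energy identity; no-neck property; loop space homology}
\subjclass[2020]{58E20, 53C43, 58E15}

\begin{document}
\begin{abstract}
We show that the energy identity and the no-neck property for Sacks--Uhlenbeck $\alpha$-harmonic maps fail as soon as the target, a closed manifold of dimension at least three, contains one nondegenerate minimal two-sphere $\omega$. On every closed surface, every number larger than $2E(\omega)$ is the limiting $\alpha$-energy of a sequence whose bubble tree consists of a constant map and two copies of $\omega$. Hence both properties fail for an open and dense set of metrics on every closed manifold of dimension at least three whose universal cover is not contractible. They also fail for null-homotopic maps into ellipsoids arbitrarily close to the round sphere, and for $\alpha$-Yang--Mills--Higgs fields with such fibers. The solutions are obtained from homology classes of a path space that can only be represented by long paths.
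\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
Let $(\Sigma,g)$ be a closed Riemannian surface and let $N\subset\R^K$ be a closed Riemannian manifold of dimension $n$, both connected. For $u:\Sigma\to N$ and $\alpha>1$, the Dirichlet energy and the $\alpha$-energy are
\[
E(u)=\frac12\int_\Sigma|du|^2dv_g,\qquad E_\alpha(u)=\int_\Sigma e_\alpha(u)\,dv_g,\qquad e_\alpha(u)=\frac12\big((1+|du|^2)^\alpha-1\big).
\]
Critical points of $E_\alpha$ are called \emph{$\alpha$-harmonic maps}. They were introduced by Sacks and Uhlenbeck \cite{SU} in order to construct harmonic maps and minimal spheres. As $\alpha\to1$, a sequence of $\alpha$-harmonic maps with bounded $\alpha$-energy subconverges, away from finitely many points, to a harmonic map $u_\infty$, and finitely many harmonic spheres $\omega^j$ split off. The \emph{energy identity} is the assertion that
\begin{equation}\label{eq:EI}
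\lim_{\alpha\to1}E_\alpha(u_\alpha)=E(u_\infty)+\sum_jE(\omega^j).
\end{equation}
The \emph{no-neck property} is the assertion that the oscillation of $u_\alpha$ tends to zero on the annuli joining these components. These are the properties one needs in order to transfer the Morse theory of $E_\alpha$ to $E$.

There are two kinds of positive results. The first restricts the sequence. The identity holds for minimizers in a fixed homotopy class \cite{CT}, under an entropy condition which can be arranged in min--max constructions \cite{Lamm}, and for sequences of bounded Morse index when $N$ has positive Ricci curvature \cite{LLW}. The second kind treats all sequences and uses symmetries of the target. Both properties hold for round spheres, by Li and Zhu \cite{LZ}, and for homogeneous targets, by Bayer and Roberts \cite{BR}. Ai, Li and Zhu \cite{ALZ} established them for the $\alpha$-Yang--Mills--Higgs ($\alpha$-YMH) fields of \cite{Song} when the fiber is a round sphere.

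For a general target, Li and Wang \cite{LW1} proved a weak form of \eqref{eq:EI}, in which a bubble of scale $r_\alpha$ contributes $\mu^2E(\omega)$, where $\mu=\lim r_\alpha^{2-2\alpha}\ge1$. They also showed that the necks converge to geodesics. In \cite{LW2} they gave an example in which \eqref{eq:EI} is false. It uses a specially constructed target, and minimizers in homotopy classes that vary along the sequence. These two papers are the closest to the present one. They leave open whether loss of energy is exceptional or typical, whether it can occur in a fixed homotopy class or in a simply connected target, and which values of $\mu$ occur.

In this paper we answer these questions. By a \emph{nondegenerate minimal sphere} we mean a conformal minimal immersion $\omega:S^2\to N$ whose second variation of area has trivial kernel on normal fields. It may have any Morse index.

\begin{thm}\label{thm:main}
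Let $n\ge3$, and suppose that $N$ contains a nondegenerate minimal sphere $\omega$. Then for every $(\Sigma,g)$ and every $\mu>1$ there are a sequence $\alpha\searrow1$ and smooth $\alpha$-harmonic maps $u_\alpha:\Sigma\to N$ with the following properties.
\begin{enumerate}
\item \emph{Bubble tree.} The maps converge to a constant in $C^1_{\rm loc}(\Sigma\setminus\{x_1,x_2\})$, where $x_1\ne x_2$. In isothermal coordinates $z$ centered at points tending to $x_i$, the maps $u_\alpha(r_iz)$ converge in $C^1_{\rm loc}(\mathbb C)$ to $\omega$, up to a rotation of $S^2$. The scales $r_i=r_i(\alpha)$ satisfy $r_i^{2-2\alpha}\to\mu$. There are no other bubbles.
\item \emph{Loss of energy.}
\[
\lim_{\alpha\to1}E_\alpha(u_\alpha)=2\mu^2E(\omega),\qquad \lim_{\alpha\to1}E(u_\alpha)=(1+\mu^2)E(\omega).
\]
\item \emph{Necks.} The oscillation of $u_\alpha$ on $\{r_i^{3/4}\le|z|\le r_i^{1/4}\}$ stays bounded away from zero. For a small fixed $r_0$, the image of each radius of $\{r_i\le|z|\le r_0\}$ has length
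\[
(\mu-1+o(1))\sqrt{E(\omega)/(2\pi(\alpha-1))}.
\]
\item \emph{Homotopy class.} If $\pi_1(N)$ is finite or $\omega$ is null-homotopic, then all $u_\alpha$ are null-homotopic.
\end{enumerate}
\end{thm}

Thus every value $\mu>1$ in the formula of Li and Wang occurs, with one and the same pair of bubbles, and the limits of critical values of $E_\alpha$ fill a half-line. By \cite{LZ}, the round $S^2$ shows that the hypothesis $n\ge3$ cannot be dropped, and the round $S^n$ shows the same for nondegeneracy.

In min--max constructions one obtains \eqref{eq:EI} by selecting good exponents $\alpha$ together with good critical points. Selecting exponents alone never suffices.

\begin{thm}\label{thm:all}
Under the assumptions of Theorem~\ref{thm:main}, let $c>2E(\omega)$. There are $c'\in(2E(\omega),c)$ and $\alpha_0>1$ such that for \emph{every} $\alpha\in(1,\alpha_0)$ there is an $\alpha$-harmonic map $u_\alpha$ with $c'\le E_\alpha(u_\alpha)\le c$, and every sequence $\alpha\searrow1$ has a subsequence along which \textup{(1)--(4)} hold for some $\mu>1$.
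\end{thm}

The hypothesis on $N$ is satisfied generically.

\begin{thm}\label{thm:generic}
Let $N$ be a closed connected smooth manifold of dimension $n\ge3$.
\begin{enumerate}
\item If the universal cover of $N$ is not contractible, then for a $C^\infty$-open and dense set of metrics on $N$ the energy identity and the no-neck property fail on every $(\Sigma,g)$.
\item If $n\ge4$, then for a residual set of metrics on $N$, the energy identity holds for all sequences of bounded $\alpha$-energy if and only if $N$ contains no nonconstant harmonic sphere.
\end{enumerate}
\end{thm}

There are also explicit examples. They show that the theorems of \cite{LZ} (for $n\ge3$) and \cite{ALZ} do not survive small analytic perturbations of the round metric. Recall that $\alpha$-YMH fields with zero Higgs potential are the critical points of
\[
\mathcal L_\alpha(A,\phi)=\frac12\int_\Sigma\big((1+|\nabla_A\phi|^2)^\alpha-1+|F_A|^2\big)dv_g,
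\]
where $A$ is a connection on a principal $G$-bundle and $\phi$ is a section of an associated fiber bundle.

\begin{cor}\label{cor:ell}
Let $a>1$.
\begin{enumerate}
\item For $n\ge3$, Theorems~\ref{thm:main} and~\ref{thm:all} apply, with $E(\omega)=4\pi$, to the ellipsoid $\{(x,y)\in\R^3\times\R^{n-2}:|x|^2+a^{-2}|y|^2=1\}$.
\item Let a compact Lie group $G$ act orthogonally on $\R^m$, and hence on the fiber
\[
\{(x,y,y')\in\R^3\times\R\times\R^m:|x|^2+a^{-2}y^2+|y'|^2=1\}.
\]
For any Yang--Mills connection $A$ on a principal $G$-bundle over $\Sigma$, there are $\alpha$-YMH fields $(A,\phi_\alpha)$ with this fiber, $\alpha\to1$ and $\mathcal L_\alpha$ bounded, for which the energy identity and the no-neck property fail.
\end{enumerate}
\end{cor}

We now describe the proof. A neck that carries energy has length of order $(\alpha-1)^{-1/2}$. Geodesics of that length may be degenerate and may have unbounded index, so we do not try to glue along a given one. Instead we add penalty terms to $E_\alpha$ which force two copies of $\omega$ to be present and spread the remaining energy along the necks. The sublevel sets of the new functional detect the homology of a space of paths with both ends on $\omega$, up to length of order $(\alpha-1)^{-1/2}$. When $n\ge3$ this space has homology at every length scale. So new classes keep crossing each energy level as $\alpha\to1$, and they produce critical points. A blow-up analysis then shows that all penalty terms vanish \emph{exactly} at these critical points.

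Penalizing a functional and showing afterwards that the penalty is inactive is a familiar strategy for semilinear equations, see \cite{dPF}. The use of loop space homology to find long geodesics goes back to Morse and Serre, and its quantitative form to Gromov \cite{Gromov}. Our use of the Pohozaev identity on the necks adapts that of \cite{LW1}.

The paper is organized as follows. Section~\ref{sec:pre} contains analytic and topological preliminaries. In Section~\ref{sec:F} we define the penalized functional and derive its Euler--Lagrange equation and a Pohozaev-type identity. In Section~\ref{sec:blow} we show that its critical points are $\alpha$-harmonic and determine their behavior. Section~\ref{sec:exist} proves Theorems~\ref{thm:main} and~\ref{thm:all}, and Section~\ref{sec:gen} proves Theorem~\ref{thm:generic} and Corollary~\ref{cor:ell}.

\section{Preliminaries}\label{sec:pre}
Throughout, $\eps=\alpha-1$ and $E_\omega=E(\omega)$. We identify the round sphere $S^2$ with $\mathbb C\cup\{\infty\}$, on which $SU(2)$ acts by rotations. We write $\Pi$ for the nearest point projection onto $N$. We fix a bound $C_N$ for the second fundamental form of $N$, so large that
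\begin{equation}\label{eq:normal}
|\langle y'-y,\nu\rangle|\le C_N|\nu||y'-y|^2\qquad\text{for }y,y'\in N,\ \nu\perp T_yN.
\end{equation}
If $\pi_1(N)$ is finite, we may lift $\omega$ to the universal cover, construct the maps there and project them. So until the end of Section~\ref{sec:exist} \emph{we assume that $\pi_1(N)$ is trivial or infinite.}

\subsection{Small energy estimates}
We use the main estimate of \cite[Prop.~3.1]{SU} in the following form. As there, it follows by applying the $W^{2,p}$ estimate to a cut-off of $u-\bar u$, successively for $p=4/3,2,4$.

\begin{lem}\label{lem:eps}
There is $\delta_0=\delta_0(N)>0$ with the following property. Let $u\in W^{2,4}(D_1,N)$ satisfy $\|\nabla u\|_{L^2}^2\le\delta_0$ and
\[
|\Delta u|\le C_N|\nabla u|^2+\delta_0(|\nabla^2u|+|\nabla u|)+\Phi
\]
for a constant $\Phi\le1$. Then $\|\nabla u\|_{W^{1,4}(D_{1/2})}\le C(\|\nabla u\|_{L^2(D_1)}+\Phi)$.
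\end{lem}

We need four more facts from \cite{SU}. Point singularities of harmonic maps of finite energy are removable. Harmonic maps from $S^2$ or $\Sigma$ with sufficiently small energy are constant. The functional $E_\alpha$ satisfies the Palais--Smale condition on $W^{1,2\alpha}(\Sigma,N)$. Its critical points are smooth when $\eps$ is small. The proofs of the last two facts are unchanged if the integrand is multiplied by a smooth positive weight and a term $\int\langle u,k(x)\rangle$ with smooth $k$ is added.

\subsection{A finite dimensional model for the bubble}
Let $\mathcal J$ be the kernel of the second variation of $E$ at $\omega$. Then
\begin{equation}\label{eq:kernel}
\mathcal J=\{d\omega(Y):Y\text{ a conformal vector field on }S^2\},
\end{equation}
compare \cite{EM}. Indeed, for $V\in\mathcal J$ the linearized Hopf differential is holomorphic on $S^2$, hence zero. So the variation $V$ is conformal and harmonic to first order, and its normal part is a Jacobi field for the area. By nondegeneracy $V=d\omega(Y)$, and then $Y$ is conformal.

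Let $\cH\subset L^2(S^2,\R^K)$ be the span of the spherical harmonics up to some degree, with the $L^2$ norm $|\cdot|$. Write $[V]$ for the orthogonal projection of $V$ to $\cH$. Put $C_0=C_N(1+\sup|\Delta\omega|)$. We fix the degree and a constant $\kappa\ge1$ so large that
\begin{equation}\label{eq:spec}
(C_0+1)\|V\|_{L^2}^2\le\tfrac14\|dV\|_{L^2}^2+\tfrac\kappa4|[V]|^2\qquad\text{for all }V\in W^{1,2}(S^2,\R^K).
\end{equation}
For $s\in\cH$ and $v\in W^{1,2}(S^2,N)$ define
\[
J_s(v)=E(v)+\tfrac\kappa2\big|[v-\omega]-s\big|^2.
\]
We have $E(v)=E_\omega+\frac12\|d(v-\omega)\|_{L^2}^2-\int\langle v-\omega,\Delta\omega\rangle$, and $\Delta\omega$ is normal to $N$. So \eqref{eq:normal} and \eqref{eq:spec} give the global inequality
\begin{equation}\label{eq:coer}
J_s(v)\ge E_\omega+\tfrac14\|v-\omega\|_{W^{1,2}}^2-\tfrac\kappa2|s|^2.
\end{equation}

\begin{lem}\label{lem:model}
There are $\delta_1>0$ and a smooth family of smooth maps $v_s$, $|s|^2\le\delta_1$, with $v_0=\omega$, such that:
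\begin{enumerate}
\item $v_s$ minimizes $J_s$;
\item every critical point $v\in W^{2,4}$ of $J_s$ with $\|v-\omega\|^2_{W^{1,2}}\le\delta_1$ equals $v_s$;
\item the function $j(s)=J_s(v_s)$ has gradient $-\kappa([v_s-\omega]-s)$, and the kernel of its Hessian at $0$ is the six-dimensional space $[\mathcal J]$.
\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{eq:coer} the Hessian of $J_0$ at $\omega$ is positive definite. The implicit function theorem gives a family $v_s$ of critical points, unique in a $W^{2,4}$-neighborhood of $\omega$. Its equation says that $\nu_s=-\Delta v_s+\kappa([v_s-\omega]-s)$ is normal to $N$. With $V=v-v_s$,
\[
J_s(v)-J_s(v_s)=\tfrac12\|dV\|_{L^2}^2+\tfrac\kappa2|[V]|^2+\int\langle V,\nu_s\rangle.
\]
For small $s$ we have $C_N|\nu_s|\le C_0$, so this is nonnegative. This proves (1). If $s\to0$ and critical points of $J_s$ of class $W^{2,4}$ tend to $\omega$ in $W^{1,2}$, then by Lemma~\ref{lem:eps} they converge in $C^1$, hence in $W^{2,4}$. This proves (2).

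The formula for $\nabla j$ holds because $v_s$ is critical. The derivative $\dot v$ of $v_s$ at $0$ in a direction $\dot s$ is the unique solution of $\mathrm{Jac}_\omega\dot v+\kappa([\dot v]-\dot s)^\top=0$, where $\mathrm{Jac}_\omega$ is the Jacobi operator of $E$. The direction $\dot s$ lies in the kernel of the Hessian if and only if $[\dot v]=\dot s$, and then $\dot v\in\mathcal J$. Conversely, if $V\in\mathcal J$ and $\dot s=[V]$, then $\dot v=V$ by uniqueness. This also shows that $[\,\cdot\,]$ is injective on $\mathcal J$.
\end{proof}

Let $\cH_0$ be the orthogonal complement of $[\mathcal J]$ in $\cH$. By the Morse lemma there is a local diffeomorphism $s_0:(\R^{k_+}\times\R^{k_-},0)\to(\cH_0,0)$ with
\begin{equation}\label{eq:morse}
j(s_0(a,b))=E_\omega+|a|^2-|b|^2.
\end{equation}

\subsection{The homology of a path space}
Homology is taken with rational coefficients. For $R\in SU(2)$ put $\ev(R)=\omega(R^{-1}\infty)$, and define
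\[
\cQ=\{(R_1,R_2,\gamma)\in SU(2)^2\times C^0([0,1],N):\gamma(0)=\ev(R_1),\ \gamma(1)=\ev(R_2)\}.
\]
The fiber of $\cQ$ over $R_1=R_2=1$ is the space $\Omega$ of loops based at $y_0=\omega(\infty)$. We say that a cycle has \emph{length at most $L$} if all its paths do.

Such a cycle can be deformed, with fixed endpoints, to a cycle of $(L+1)$-Lipschitz broken geodesics with at most $C(L+1)$ equally spaced breaks. To do so, inscribe fine broken geodesics, reparametrize proportionally to the sum of arc length and the old parameter, and inscribe again. The new cycle lies in a manifold of dimension at most $C(L+1)$.

\begin{lem}\label{lem:top}
Let $n\ge3$. There are a constant $C_1$ and, for all large integers $m$, classes $\zeta_m\in H_*(\cQ)$ such that $\zeta_m$ is represented by a cycle in $\Omega$ of length at most $C_1m$, but by no cycle in $\cQ$ of length at most $m/C_1$.
\end{lem}
\begin{proof}
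Suppose that $\pi_1(N)$ is infinite. Since $SU(2)$ is simply connected, $\pi_0(\cQ)=\pi_1(N)$. A component of $\cQ$ containing a path of length $L$ contains a loop in $\Omega$ of length at most $L+C$. The universal cover is unbounded, so some element of $\pi_1(N,y_0)$ has minimal length within $\operatorname{diam}N$ of $m$. We take for $\zeta_m$ its class in $H_0(\cQ)$.

Now let $N$ be simply connected. We refer to \cite{FHT} for the rational homotopy theory used below. By the Milnor--Moore theorem, $U=H_*(\Omega)$ is the enveloping algebra of the graded Lie algebra $\mathfrak L=\pi_*(\Omega)\otimes\Q$. Let $\fc\in\mathfrak L_2$ be the class of $\ev:S^3\to N$. This map is the composition of $\omega$ with a Hopf map, so $2\fc$ is, up to sign, the Whitehead square of $\omega$.

We first show that there is $\mathfrak z\in\mathfrak L\setminus\Q\fc$ of some even degree $l$. Otherwise $\fc$ spans $\pi_{\rm odd}(N)\otimes\Q$. If $\fc=0$, the minimal model of $N$ has no odd generator. Then $H^*(N)$ is a polynomial algebra, which is impossible. If $\fc\ne0$, the model has exactly one odd generator $y$, of degree $3$, and $dy\ne0$ because $\fc$ is a multiple of a Whitehead product. Each even generator $x$ satisfies $dx=yP$ for a polynomial $P$ in the even generators, and $0=d^2x=(dy)P$ gives $P=0$. So $H^*(N)$ is a polynomial algebra modulo the single quadratic relation $dy$. Since it is finite dimensional, it equals $H^*(S^2)$. This contradicts $H^n(N)\ne0$.

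Next, $U/(\fc U+U\fc)$ injects into $H_*(\cQ)$. To see this, let $\cQ_1=\{R_1=1\}$ and consider the Wang sequences of the fibrations
\[
\Omega\to\cQ_1\to S^3,\qquad \cQ_1\to\cQ\to S^3.
\]
Up to sign, their Wang homomorphisms are the right action of $\fc$ on $U$ and the left action of $\fc$ on $H_*(\cQ_1)$. If $\fc=0$, both fiber inclusions are therefore injective in homology. If $\fc\ne0$, right multiplication by $\fc$ is injective by the Poincar\'e--Birkhoff--Witt theorem. Then $H_*(\cQ_1)=U/U\fc$, and the second sequence gives the assertion.

Let $\bar U=U/U\fc$, and let $\bar U^{(m)}$ be the span of the products of at most $m$ elements of $\mathfrak L$. It contains all elements of degree at most $m$. It is preserved by left multiplication by $\fc$, since $\fc x=[\fc,x]+x\fc$. If $\bar U/\fc\bar U$ vanished in all degrees in $(m,(m+1)l]$, then by induction on the degree $\bar U^{(m)}$ would contain $\mathfrak z^{m+1}$. This contradicts the Poincar\'e--Birkhoff--Witt theorem, applied to an ordered basis that contains $\mathfrak z$ and, if $\fc\ne0$, ends with $\fc$.

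So some class in $H_i(\Omega)$ with $m<i\le(m+1)l$ has nonzero image $\zeta_m$ in $H_i(\cQ)$. By Gromov's theorem \cite{Gromov} (see also \cite[Ch.~5]{Pat}), in a closed simply connected manifold every class in $H_i(\Omega)$ is represented by a cycle of length at most $Ci$. On the other hand, if $\zeta_m$ is represented by a cycle of length at most $L$, then $m<i\le C(L+1)$ by the remark before the lemma.
\end{proof}

\section{The penalized functional, its Euler--Lagrange equation and the Pohozaev-type identity}\label{sec:F}

\subsection{The penalized functional}
Write $g=e^{2\phi}g_0$, where $g_0$ has constant curvature $K_0$. After scaling $g_0$, each $g_0$-orthonormal frame $e$ at a point $x$ determines a conformal chart $\varphi_e:D_1\to\Sigma$ with
\[
\varphi_e(0)=x,\qquad d\varphi_e(0)=e,\qquad \varphi_e^*g_0=(1+K_0|z|^2/4)^{-2}|dz|^2.
\]
Let $G$ be the Green function of $g_0$, normalized so that $G+\log\dist_{g_0}$ is $C^1$ near the diagonal. For $x_1\ne x_2$ put $\Gamma=G(\cdot,x_1)-G(\cdot,x_2)$. Let $z$ be a chart as above at $x_1$, and let $\xi$ be the unit vector at $x_1$ pointing away from $x_2$. If $\dist_{g_0}(x_1,x_2)=d$ is small, then $\partial_\xi(\Gamma+\log|z|)(x_1)=1/d+O(1)$. We fix $d$ so small that
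\begin{equation}\label{eq:d}
\partial_\xi(\Gamma+\log|z|)(x_1)>\sup|d\phi|_{g_0}\qquad\text{whenever }\dist_{g_0}(x_1,x_2)=d,
\end{equation}
and that the discs $\{|z|\le d/3\}$ about any two points at distance at least $d$ are disjoint.

The other constants are chosen in the following order.
\begin{itemize}
\item $\delta\in(0,1)$ is small, depending only on $(\Sigma,g)$, $N$ and $\omega$. The requirements appear in Steps 1--3 of Section~\ref{sec:blow} and in Section~\ref{ss:theta}.
\item $\Lambda>2E_\omega$ is arbitrary, and $\tau_+=\log(\Lambda/E_\omega)$.
\item $\Psi:\R\to[0,\infty)$ is smooth and nondecreasing with bounded derivative, vanishes on $(-\infty,\delta]$, and satisfies $\Psi(2\delta)>\Lambda+1$.
\item For $\rho>0$ let $\beta:\R^{k_-}\to\R^{k_-}$ be smooth, with $|\beta(b)|\le|b|$, $\beta(b)=b$ for $|b|\le\rho$, and $\beta(b)=0$ for $|b|\ge2\rho$. Put
\[
s(a,b)=s_0(a,\beta(b)),\qquad \Upsilon(b)=|b|^2-|\beta(b)|^2.
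\]
We take $\rho$ so small that
\begin{equation}\label{eq:rho}
e^{\tau_+}\big(\kappa|s(a,b)|^2+|a|^2+|b|^2\big)\le\delta/2\qquad\text{for }|a|\le\rho,\ |b|\le3\rho.
\end{equation}
\item $\tau_-\in(0,\tau_+)$ is arbitrary, and $M$ is an integer with
\begin{equation}\label{eq:M}
M>8(\Lambda+1)e^{\tau_+}\tau_+/(\delta\tau_-).
\end{equation}
\end{itemize}
Finally $\alpha$ is close to $1$, depending on all these choices. By \eqref{eq:morse}, for $|a|\le\rho$ and all $b$,
\begin{equation}\label{eq:red}
j(s(a,b))-\Upsilon(b)=E_\omega+|a|^2-|b|^2.
\end{equation}

Let $P$ be the manifold with corners consisting of all $p=(e_i,\tau_i,R_i,a_i,b_i)_{i=1,2}$, where $e_i$ is a frame at a point $x_i$ and
\[
\dist_{g_0}(x_1,x_2)\ge d,\quad \tau_i\in[\tau_-,\tau_+],\quad R_i\in SU(2),\quad |a_i|\le\rho,\quad b_i\in\R^{k_-}.
\]
To $p$ we associate
\[
T_i=\frac{\tau_i}{2\eps},\qquad r_i=e^{-T_i},\qquad \mu_i=e^{\tau_i}=r_i^{-2\eps},\qquad s_i=s(a_i,b_i),\qquad B_i=\varphi_{e_i}(D_{d/4}).
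\]
Note that $r_i$ tends to zero faster than any power of $\eps$. On $B_i$ we use cylindrical coordinates $(t,\theta)$, where $|z|=e^{-t}$ and $t\ge t_0=\log(4/d)$. Fix $\chi\in C_c^\infty(D_{d/4})$ equal to $1$ near $0$. For $y\in S^2$ and $u:\Sigma\to N$ put
\begin{gather*}
\psi_i(y)=\varphi_{e_i}(r_iR_iy),\qquad \chi_i(y)=\chi(r_iR_iy),\qquad \omega_i=\omega\circ\psi_i^{-1},\\
\tilde u_i=\chi_i\cdot(u\circ\psi_i),\qquad \ell_i=[\tilde u_i-\omega]-s_i\in\cH.
\end{gather*}
Here $\tilde u_i$ is extended by zero. After a change of variables, the components of $[\tilde u_i]$ are integrals of $u$ against kernels that are smooth in $(x,p)$.

We cut $\Sigma$ into $2M+1$ pieces. Take a smooth partition of unity $\{\eta_k\}_{|k|\le M}$ on $[-1,1]$ such that $\eta_k$ is supported within distance $3/(4M)$ of $k/M$. Compose it with the function equal to $(-1)^i\min(t/T_i,1)$ on $B_i$ and to $0$ elsewhere. The resulting functions on $\Sigma$, still called $\eta_k$, are smooth in $(x,p)$. The $i$-th bubble lies in the piece with index $k(i)=(-1)^iM$. Define
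\[
\cE_k=\int_\Sigma\eta_ke_\alpha(u)\quad(|k|<M),\qquad \cE_{k(i)}=\int_\Sigma\eta_{k(i)}e_\alpha(u)+\mu_i\Big(\frac\kappa2|\ell_i|^2-E_\omega\Big).
\]
The \emph{penalized functional} is the $C^1$ function on $\cX_\alpha=W^{1,2\alpha}(\Sigma,N)\times P$ given by
\begin{equation}\label{eq:F}
\begin{split}
\cF_\alpha(u,p)&=E_\alpha(u)+\sum_i\mu_i\Big(\frac\kappa2|\ell_i|^2-\Upsilon(b_i)\Big)+\sum_k\Psi(\cE_k)\\
&=\sum_k\big(\cE_k+\Psi(\cE_k)\big)+\sum_i\mu_i\big(E_\omega-\Upsilon(b_i)\big).
\end{split}
\end{equation}
A tangent vector to $\cX_\alpha$ is \emph{admissible} if it does not point out of $P$. A point is \emph{critical} if $d\cF_\alpha\ge0$ on all admissible vectors. If $|b_i|\ge2\rho$, then
\begin{equation}\label{eq:exit}
\partial\cF_\alpha/\partial|b_i|=-2\mu_i|b_i|\le-4\rho.
\end{equation}
In particular $|b_1|,|b_2|<2\rho$ at critical points.

\subsection{Local energy bounds}
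We measure the distance from the model configuration by
\[
\cD_k=\int_\Sigma\eta_k|du|^2\quad(|k|<M),\qquad \cD_{k(i)}=\int_\Sigma\eta_{k(i)}|d(u-\omega_i)|^2+\|\tilde u_i-\omega\|_{L^2}^2.
\]

\begin{lem}\label{lem:D}
Suppose that $\cF_\alpha(u,p)<\Lambda$ and $|b_1|,|b_2|\le3\rho$.
\begin{enumerate}
\item If $\alpha$ is close to $1$, then $E_\alpha(u)\le\Lambda+1$ and $\cD_k\le10\delta$ for all $k$.
\item If $b_1=b_2=0$, then $\sum_k\cD_k\le C(\cF_\alpha(u,p)-2E_\omega)+o(1)$. Here $C$ depends only on $N$ and $\omega$, and $o(1)\to0$ uniformly as $\alpha\to1$.
\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{eq:rho}, $E_\alpha(u)+\sum\Psi(\cE_k)\le\Lambda+1$. Hence $\cE_k<2\delta$ for all $k$. For $|k|<M$ we have $\cD_k\le2\cE_k$.

Now let $k=k(i)$, and consider any sequence of such pairs with $\alpha\to1$. After passing to a subsequence, $p$, $\cE_k$ and $\cD_k$ converge. Also $u\circ\psi_i$ converges weakly in $W^{1,2}_{\rm loc}$, on $S^2$ minus a point, to some $v\in W^{1,2}(S^2,N)$, and $\tilde u_i\to v$ in $L^2$. Let $\mu,s$ be the limits of $\mu_i,s_i$. Expanding the square and using weak convergence, we find $\Delta_0\ge0$ with
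\[
\lim\cD_k=\|v-\omega\|_{W^{1,2}}^2+\Delta_0,\qquad \lim\int\eta_k|du|^2=2E(v)+\Delta_0.
\]
We have $e_\alpha(u)\ge\frac12(1+|du|^2)^\eps|du|^2$. On a compact subset of the punctured sphere, at points where $|d(u\circ\psi_i)|\ge\eps$, the factor $(1+|du|^2)^\eps$ is at least $(C^{-1}\eps^2r_i^{-2})^\eps=\mu+o(1)$. By lower semicontinuity,
\[
\liminf\int\eta_k\big(e_\alpha(u)-\tfrac12|du|^2\big)\ge(\mu-1)E(v).
\]
Together with \eqref{eq:coer}, this gives
\begin{equation}\label{eq:end}
\lim\cE_k\ge\mu\big(J_s(v)-E_\omega\big)+\tfrac12\Delta_0\ge\tfrac14\lim\cD_k-\tfrac\kappa2\mu|s|^2.
\end{equation}
So $\lim\cD_k\le9\delta$ by \eqref{eq:rho}, which proves (1).

If $b_i=0$, then $J_s(v)-E_\omega\ge j(s)-E_\omega=\lim|a_i|^2\ge|s|^2/C$. The first inequality in \eqref{eq:end} now bounds $\mu|s|^2$ by $C\lim\cE_k$, and the second gives $\lim\cD_k\le C\lim\cE_k$. Since $\sum\cE_k\le\cF_\alpha-2E_\omega$ by \eqref{eq:F}, we obtain (2).
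\end{proof}

\subsection{The Euler--Lagrange equation and the Pohozaev-type identity}
Let $(u,p)$ be a critical point. Put
\[
f=(1+|du|^2)^\eps,\qquad \varpi=1+\sum_k\Psi'(\cE_k)\eta_k.
\]
The weight $\varpi$ equals a constant $\varpi_0$ outside $B_1\cup B_2$ and a constant $\varpi_i$ on the part of $B_i$ where $t\ge(1-\frac1{4M})T_i$. On $B_i$ it is a function of $2\eps t$ with bounded derivatives of all orders, and $1\le\varpi\le C$. For every field $V$ tangent to $N$ along $u$,
\begin{equation}\label{eq:EL}
\int_\Sigma\varpi\alpha f\langle du,dV\rangle+\sum_i\varpi_i\mu_i\kappa\langle\ell_i,\chi_iV\circ\psi_i\rangle_{L^2}=0.
\end{equation}
In particular $u$ is smooth. Define
\[
S_u=\langle du\otimes du\rangle-\tfrac12|du|^2g,\qquad q=\tfrac\alpha2f|du|^2-e_\alpha=\eps e_\alpha-\tfrac\alpha2(f-1).
\]
From $f-1\le\eps|du|^2$ and $f-1\le\eps f\log(1+|du|^2)\le\eps f|du|$ we get
\begin{equation}\label{eq:q}
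0\le q\le\eps e_\alpha,\qquad q=\eps e_\alpha+O(\eps f|du|),\qquad e_\alpha=\tfrac12f|du|^2+O(\eps f|du|).
\end{equation}
Let $X$ be a vector field on $\Sigma$. Taking $V=du(X)$ in \eqref{eq:EL} and integrating by parts gives
\begin{equation}\label{eq:inner}
\int_\Sigma\Big(X(\varpi)e_\alpha-\varpi\alpha f\langle S_u,\nabla X\rangle-\varpi q\dv X\Big)=\sum_i\varpi_i\mu_i\kappa\langle\ell_i,\chi_i\,du(X)\circ\psi_i\rangle_{L^2}.
\end{equation}
On $B_i$ write $g=\lambda^2(dt^2+d\theta^2)$, so that $\lambda\asymp e^{-t}$ and $\partial_t\log\lambda=-1+O(e^{-t})$. Set
\[
H_i(t)=\int_0^{2\pi}\Big(\frac{\alpha f}2\big(|u_t|^2-|u_\theta|^2\big)+q\lambda^2\Big)d\theta.
\]
In these coordinates the area form of $S^2$ is $\cosh^{-2}(T_i-t)\,dt\,d\theta$, and $\ell_i$ is bounded. Choosing for $X$ the product of $\partial_t$ with a test function of $t$, we obtain the Pohozaev-type identity
\begin{equation}\label{eq:Poh}
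(\varpi H_i)'=-\int_0^{2\pi}\Big(\big(2+O(e^{-t})\big)\varpi q+\varpi'e_\alpha\Big)\lambda^2d\theta+O\Big(e^{-2(T_i-t)}\sup_\theta|u_t|\Big)
\end{equation}
for $t_0\le t\le T_i$.

\section{The blow-up analysis of critical points}\label{sec:blow}
In this section we remove the penalty terms.

\begin{prop}\label{prop:crit}
Let $(u_\alpha,p_\alpha)$ be critical points of $\cF_\alpha$ along a sequence $\alpha\to1$, and suppose that
\[
\cF_\alpha(u_\alpha,p_\alpha)\to c\in(2e^{2\tau_-}E_\omega,\Lambda).
\]
Then, along a subsequence, $u_\alpha$ is $\alpha$-harmonic, $\cF_\alpha(u_\alpha,p_\alpha)=E_\alpha(u_\alpha)$, and \textup{(1)--(3)} of Theorem~\ref{thm:main} hold with $2\mu^2E_\omega=c$.
\end{prop}

\begin{proof}
We drop the index $\alpha$ and pass to subsequences freely. In particular $p$ and the numbers $\Psi'(\cE_k)$ converge. In limiting formulas, $x_i,\tau_i,\mu_i,s_i,\varpi$ and so on denote the limits.

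Let $\hat g$ be the conformal metric that equals $(r_i^2+|z|^2)^{-1}|dz|^2$ on $B_i$, equals $g$ outside the discs $\{|z|\le d/3\}$, and is interpolated by a fixed cut-off in between. These metrics have uniformly bounded geometry, and the logarithm of the conformal factor $g/\hat g$ has bounded $\hat g$-gradient. Below, $\nabla u$, $\Delta u$ and $\dist$ refer to $\hat g$, while $|du|$ refers to $g$. Put
\[
w=r_i(r_i^2+|z|^2)^{-1/2}\ \text{ on }B_i,\qquad w=0\ \text{ elsewhere},\qquad W=\sqrt\eps+\sqrt w.
\]
Then $w\asymp e^{-(T_i-t)}$ for $t_0\le t\le T_i$, and $|\nabla\omega_i|\le Cw$. Since $|\nabla\log w|\le1$ in $B_i$ and $w\le\eps$ near $\partial B_i$,
\begin{equation}\label{eq:W}
W(y')\le Ce^{\dist(y,y')/2}W(y)\qquad\text{for all }y,y'\in\Sigma.
\end{equation}

\step{1}{First bounds}
Dividing \eqref{eq:EL} by $\varpi\alpha f\ge1$, we find
\begin{equation}\label{eq:nondiv}
|\Delta u|\le C_N|\nabla u|^2+C\eps(|\nabla^2u|+|\nabla u|)+Cw^2.
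\end{equation}
A $\hat g$-ball of bounded radius meets the supports of at most two $\eta_k$. By Lemma~\ref{lem:D}, $\int|\nabla u|^2\le40\delta$ on all balls of some fixed small radius. We require $40\delta\le\delta_0$. Then Lemma~\ref{lem:eps} bounds $\nabla u$ in $W^{1,4}$ on all unit balls. Hence $|\nabla u|\le C$ and
\[
1\le f\le\big(1+C\max_ir_i^{-2}\big)^\eps\le C.
\]
It follows that $\int_{t_0}^{T_i}|H_i|\,dt\le C$, so $|H_i|\le C\eps$ at some point of $[t_0,T_i/2]$. We integrate \eqref{eq:Poh} from that point, using $q\le\eps e_\alpha$ and $|\varpi'|\le C\eps$. This gives
\begin{equation}\label{eq:H}
|H_i(t)|\le C\big(\eps+e^{-2(T_i-t)}\big),\qquad t_0\le t\le T_i.
\end{equation}

\step{2}{The sharp gradient estimate}
Let $y=y_\alpha$ be points with $w(y)\to0$. Then $(\Sigma,\hat g,y)$ subconverges either to the flat cylinder, or to $\Sigma\setminus\{x_1,x_2\}$ with two cylindrical ends.

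\begin{clm}
Suppose that $W(y)\le\gamma_\alpha\to0$ and $|\nabla u|\le C\gamma_\alpha e^{\dist(\cdot,y)/2}$. Then $(u-u(y))/\gamma_\alpha$ subconverges in $C^1_{\rm loc}$. Up to an additive constant, the limit is $At$ in the first case and $A\Gamma$ in the second, for some $A\in\R^K$.
\end{clm}

Indeed, $w^2\le W^4=o(\gamma_\alpha)$ at bounded distance from $y$. By \eqref{eq:nondiv} the normalized maps are bounded in $W^{2,4}_{\rm loc}$, and they subconverge to a harmonic function. Its gradient grows at most like $e^{|t|/2}$, so on each end all exponentially growing Fourier modes vanish. On the cylinder the limit is therefore affine in $t$. On the punctured surface it has at worst logarithmic poles, with opposite fluxes. This proves the claim.

We now show that
\begin{equation}\label{eq:grad}
|\nabla u|\le CW\qquad\text{on }\Sigma.
\end{equation}
Otherwise choose $y$ with $|\nabla u|(y)/W(y)\ge\frac12\sup|\nabla u|/W\to\infty$, and put $\gamma_\alpha=|\nabla u|(y)$. Since $\nabla u$ is bounded, $w(y)\to0$. Near $y$ the maps $u$ subconverge in $C^1_{\rm loc}$ to a harmonic map with $\int|\nabla u|^2\le20\delta$. It extends to $S^2$ or to $\Sigma$, and is constant if $\delta$ is small. Hence $\gamma_\alpha\to0$. By \eqref{eq:W} the claim applies, and $A\ne0$.

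In the first case $u_\theta=o(\gamma_\alpha)$ and $|u_t|\asymp\gamma_\alpha$ on the circle through $y$. In the second case $f\to1$ on the circle $t=t_0$, and
\begin{equation}\label{eq:Hopf}
\frac12\int_0^{2\pi}(\Gamma_t^2-\Gamma_\theta^2)\,d\theta=\pi\qquad\text{for all }t\ge t_0.
\end{equation}
Since $q\ge0$, in both cases $H_i\ge\gamma_\alpha^2/C$ on a circle at bounded distance from $y$. But \eqref{eq:H} gives $|H_i|\le CW(y)^2=o(\gamma_\alpha^2)$ there. This contradiction proves \eqref{eq:grad}.

Now the claim applies with $\gamma_\alpha=W(y)$. Taking $y$ outside $B_1\cup B_2$, we find $A\in\R^K$ with
\begin{equation}\label{eq:base}
\eps^{-1/2}du\to A\,d\Gamma\qquad\text{locally uniformly on }\Sigma\setminus\{x_1,x_2\}.
\end{equation}
On the necks we use the variable $\sigma=2\eps t$. Uniformly for $\sigma$ in compact subsets of $(0,\tau_i)$, the claim gives
\begin{equation}\label{eq:radial}
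u_\theta=o(\sqrt\eps),\qquad \osc_\theta u_t=o(\sqrt\eps).
\end{equation}

\step{3}{The limiting distribution of energy}
The maps $u\circ\psi_i$ converge in $C^1_{\rm loc}(S^2\setminus\{R_i^{-1}\infty\})$ to a map $v_i$ with $\|v_i-\omega\|^2_{W^{1,2}}\le10\delta$. The functions $f\circ\psi_i$ are bounded, and tend to $\mu_i$ wherever $dv_i\ne0$. So \eqref{eq:EL} shows that $v_i$ is a critical point of $J_{s_i}$ away from the puncture, and hence weakly on $S^2$. By \eqref{eq:grad}, $|dv_i|^2$ is at most $C$ divided by the distance to the puncture. Thus $\Delta v_i\in L^{p'}$ for all $p'<2$, and then $v_i\in W^{2,4}$. We require $10\delta\le\delta_1$. Lemma~\ref{lem:model} gives
\begin{equation}\label{eq:vi}
v_i=v_{s_i},\qquad -\kappa\ell_i\to\nabla j(s_i).
\end{equation}

Regard $H_i/(2\eps)$ as a function of $\sigma$. By \eqref{eq:Poh} and \eqref{eq:grad}, these functions are uniformly Lipschitz for $2\eps t_0\le\sigma\le\sigma_1$, whenever $\sigma_1<\tau_i$. So they converge to a function $h_i$ on $[0,\tau_i)$. By \eqref{eq:base} and \eqref{eq:Hopf}, the initial value is the same for both necks:
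\[
h_1(0)=h_2(0)=h_0:=\pi|A|^2/2.
\]
For $\sigma$ in compact subsets of $(0,\tau_i)$, the quantity $|du|\lambda^2\le C\lambda$ is smaller than any power of $\eps$. So \eqref{eq:q} and \eqref{eq:radial} give
\[
\int_0^{2\pi}e_\alpha\lambda^2d\theta=H_i+o(\eps),\qquad \int_0^{2\pi}q\lambda^2d\theta=\eps H_i+o(\eps^2).
\]
In the limit \eqref{eq:Poh} becomes $\partial_\sigma(\varpi h_i)=-\varpi h_i-h_i\partial_\sigma\varpi$. Therefore
\begin{equation}\label{eq:h}
h_i(\sigma)=h_0\varpi_0^2\,e^{-\sigma}\varpi(\sigma)^{-2}.
\end{equation}
By \eqref{eq:grad}, the energy outside $B_1\cup B_2$ is $O(\eps)$. Likewise, a $\sigma$-interval of length $l$ contained in $\{t\le T_i-L\}$ carries energy at most $C(l+e^{-L})$. So in the limit the $\alpha$-energy consists of exactly the masses $\mu_iE(v_i)$ on the bubbles and the measures $h_i\,d\sigma$ on the necks $(0,\tau_i)$.

\step{4}{The terms $\Psi$ and $\Upsilon$ vanish}
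At most $(\Lambda+1)/\delta$ of the indices $|k|<M$ satisfy $\cE_k>\delta$. The support of each $\eta_k$ covers a fraction at most $3/(2M)$ of a neck. So by \eqref{eq:M}, $\varpi=1$ on at least half of $(0,\tau_1)$, and \eqref{eq:h} gives
\[
\tfrac12\tau_-e^{-\tau_+}h_0\varpi_0^2\le\Lambda+1.
\]
Since $h_i\le h_0\varpi_0^2$, the contribution of the necks to any one $\lim\cE_k$ is at most
\[
\frac{2\tau_+}M\,h_0\varpi_0^2\le\frac{4(\Lambda+1)e^{\tau_+}\tau_+}{M\tau_-}<\frac\delta2.
\]
The only other contribution occurs for $k=k(i)$. It equals $\mu_i(j(s_i)-E_\omega)\le\mu_i|a_i|^2\le\delta/2$. Hence $\cE_k<\delta$ for all $k$ when $\alpha$ is close to $1$. So the terms $\Psi(\cE_k)$ vanish in a neighborhood of $(u,p)$, and $\varpi\equiv1$.

The variation $(\dot a_i,\dot b_i)=(-a_i,b_i)$ is admissible. By \eqref{eq:vi} and \eqref{eq:red}, the derivative of $\cF_\alpha$ in this direction tends to $-2\mu_i(|a_i|^2+|b_i|^2)$. Hence $a_i,b_i\to0$. Consequently $\Upsilon$ vanishes near $b_i$, $v_i=\omega$, and $\ell_i\to0$. The measures $e_\alpha dv_g$ converge to point masses $m_i$ at $x_i$, where
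\begin{equation}\label{eq:m}
m_i=\mu_iE_\omega+h_0(1-\mu_i^{-1}),\qquad m_1+m_2=c.
\end{equation}

\step{5}{The scales and positions are interior}
Vary $e_i$ and $\log r_i$ with bounded velocity. The field $X=\dot\psi_i\circ\psi_i^{-1}$ is conformal. We cut it off between $|z|=d/4$ and $|z|=d/3$. The function $\dot\chi_i$ is bounded and supported in a set of area $O(r_i^2)$, and $\dot\mu_i=O(\eps)$. Thus
\[
\dot\cF_\alpha=\mu_i\kappa\langle\ell_i,\chi_i\,du(X)\circ\psi_i\rangle_{L^2}+O(r_i^2)+O(\eps|\ell_i|^2).
\]
We evaluate the first term by \eqref{eq:inner}. The function $\langle S_u,\nabla X\rangle$ vanishes on $B_i$, and elsewhere we can use \eqref{eq:base}. Since $du$ is bounded in $L^2$ and tends to zero almost everywhere, $\int|du|\to0$. So by \eqref{eq:q} the measures $\eps^{-1}q\,dv_g$ and $e_\alpha dv_g$ have the same limit. As $S_\Gamma$ is divergence free, we obtain
\begin{equation}\label{eq:force}
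\lim\eps^{-1}\dot\cF_\alpha=|A|^2\lim_{\varrho\to0}\int_{|z|=\varrho}S_\Gamma(X,\nu)-m_i\dv_gX(x_i),
\end{equation}
where $\nu$ is the outer normal of the disc. The integral is conformally invariant, so it can be computed in the metric $|dz|^2$.

For the variation $r_i\partial_{r_i}$ the field is $X=z$, and \eqref{eq:force} equals
\[
\pi|A|^2-2m_i=2\mu_i^{-1}(h_0-\mu_i^2E_\omega).
\]
By \eqref{eq:m}, $\mu_iE_\omega\le c<\Lambda$, so $\tau_i<\tau_+$. It is therefore admissible to decrease $r_i$. Hence
\[
h_0\le\mu_i^2E_\omega,\qquad\text{with equality if }\tau_i>\tau_-.
\]
If one of the $\tau_i$ equals $\tau_-$, these relations force the other to equal $\tau_-$ too. Then \eqref{eq:m} gives $c\le2e^{2\tau_-}E_\omega$, contrary to the hypothesis. So both $\tau_i$ are interior, and
\begin{equation}\label{eq:bal}
\mu_1=\mu_2=:\mu,\qquad h_0=m_1=m_2=\mu^2E_\omega,\qquad c=2\mu^2E_\omega.
\end{equation}

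Suppose that $\dist_{g_0}(x_1,x_2)=d$ in the limit. Move $x_1$ away from $x_2$ with unit velocity $\xi$, and transport $e_1$ in parallel. This variation is admissible. Its field is the $g_0$-Killing field $X=\xi+K_0\bar\xi z^2/4$, so $\dv_gX(x_1)=2d\phi(\xi)$. On $|z|=\varrho$ the Euclidean gradient of $\Gamma$ is $-\nu/\varrho+\Xi+O(\varrho)$, where $\Xi$ is the gradient of $\Gamma+\log|z|$ at $0$. Hence
\[
S_\Gamma(X,\nu)=\frac{\xi\cdot\nu}{2\varrho^2}-\frac{\Xi\cdot\xi}\varrho+O(1).
\]
Since $2\pi|A|^2=4m_1$, the limit \eqref{eq:force} equals $-m_1(4\,\Xi\cdot\xi+2d\phi(\xi))$. This is negative by \eqref{eq:d}, a contradiction. Thus $p$ is an interior point of $P$ for $\alpha$ close to $1$, and $d\cF_\alpha(u,p)=0$.

\step{6}{The vectors $\ell_i$ vanish}
Varying $(a_i,b_i)$ shows that $\ell_i\perp\cH_0$. Consider six further variations: three of $R_i$, the dilation $r_i\partial_{r_i}$, and two parallel translations of $e_i$ with speed $r_i$. They correspond to conformal vector fields $Y_\alpha^1,\dots,Y^6_\alpha$ on $S^2$. In the coordinate $R_iy$, these converge to the generators of the rotations of $S^2$, the dilations of $\mathbb C$ and the translations of $\mathbb C$. The limits $Y^1,\dots,Y^6$ form a basis of the conformal vector fields.

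For each of these variations $\|\dot\chi_i\|_{L^1}=O(r_i)$. Moreover $\chi_id(u\circ\psi_i)\rightharpoonup d\omega$ in $L^2$. So the derivative of $[\tilde u_i]$ is $[d\omega(Y^l)]+o(1)$, and $\dot\cF_\alpha=0$ gives
\[
\big\langle\ell_i,[d\omega(Y^l)]+o(1)\big\rangle=O(\eps|\ell_i|^2),\qquad l=1,\dots,6.
\]
By \eqref{eq:kernel} and Lemma~\ref{lem:model}, the vectors $[d\omega(Y^l)]$ form a basis of $\cH_0^\perp$. Hence $|\ell_i|\le o(1)|\ell_i|$, and $\ell_i=0$ for $\alpha$ close to $1$. By \eqref{eq:EL} the map $u$ is $\alpha$-harmonic, and by \eqref{eq:F} we have $\cF_\alpha(u,p)=E_\alpha(u)$.

\step{7}{The asymptotic behavior}
We have already found the two bubbles. By \eqref{eq:grad}, the weak limit is constant and there is no other bubble. With \eqref{eq:bal} this gives (1) and the first limit in (2).

For $\sigma$ in compact subsets of $(0,\log\mu)$, we have $H_i=2\eps\mu^2E_\omega e^{-\sigma}+o(\eps)$. By \eqref{eq:radial}, $|u_t|^2\asymp\eps$. Hence $f=e^\sigma+o(1)$, and
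\[
|u_t|^2=\frac{2\eps}\pi\mu^2E_\omega e^{-2\sigma}+o(\eps).
\]
We integrate with $dt=d\sigma/(2\eps)$, using \eqref{eq:grad} near the ends. Each neck has Dirichlet energy $\frac12(\mu^2-1)E_\omega+o(1)$, which gives the second limit in (2). Integrating $|u_t|$ gives the length in (3).

Finally, let $\eta\ge0$ be a nonzero smooth function of $t/T_i$ supported in $(\frac14,\frac34)$, and let $y_1$ be a value of $u$ on the corresponding annulus. The $\alpha$-harmonic map equation gives $|\dv(f\,du)|\le C_Nf|du|^2$. Testing with $\eta(u-y_1)$ yields
\[
\int\eta f|du|^2\le C\osc u\,\Big(\int\eta f|du|^2+\sqrt\eps\Big),
\]
where the oscillation is taken over the annulus. The left side has a positive limit, so the oscillation is bounded below.
\end{proof}

\section{The failure of the energy identity}\label{sec:exist}
It remains to find critical points of $\cF_\alpha$ at the required levels. If $N$ is simply connected or $\omega$ is null-homotopic, we replace $W^{1,2\alpha}(\Sigma,N)$ in the definition of $\cX_\alpha$ by the component of the constant maps. This will give property (4). For $2E_\omega<c\le\Lambda$ put
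\[
\cX_\alpha^c=\{\cF_\alpha<c\},\qquad \mathcal Y=\{\max_i|b_i|>2\rho\},\qquad \mathcal Z=\{b_1=b_2=0\}.
\]

\subsection{From sublevel sets to paths}\label{ss:theta}
Let $(u,p)\in\cX_\alpha^\Lambda\cap\mathcal Z$, and let $L_0$ be a large constant. For $t_0\le t\le T_i-L_0$ let $\bar u_i(t)$ be the mean of $u$ over $[t,t+1]\times S^1\subset B_i$. Consider the curve in $\R^K$ that passes successively through
\[
\ev(R_1),\quad \bar u_1(T_1-L_0),\quad \bar u_1(t_0),\quad \bar u_2(t_0),\quad \bar u_2(T_2-L_0),\quad \ev(R_2).
\]
Its second and fourth pieces follow $\bar u_1$ and $\bar u_2$, and the other three are segments. Each piece is parametrized linearly on a fifth of $[0,1]$.

By Lemma~\ref{lem:D}(1) and the Poincar\'e inequality,
\begin{gather*}
\dist(\bar u_i(t),N)\le C(\sqrt\delta+e^{-L_0}),\qquad |\bar u_1(t_0)-\bar u_2(t_0)|\le C\sqrt\delta,\\
|\bar u_i(T_i-L_0)-\ev(R_i)|\le C(e^{L_0}\sqrt\delta+e^{-L_0}).
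\end{gather*}
The last bound uses the $L^2$ term in $\cD_{k(i)}$. The constants depend only on $(\Sigma,g)$, $N$ and $\omega$. We fix $L_0$ large and then $\delta$ small, so that the curve lies in a small tubular neighborhood of $N$. Projecting it by $\Pi$ and recording $R_1,R_2$, we obtain a continuous map
\[
\Theta_\alpha:\cX_\alpha^\Lambda\cap\mathcal Z\to\cQ.
\]
The speed $|\bar u_i'(t)|$ is bounded by the $L^2$ norm of $u_t$ on $[t,t+1]\times S^1$, and $|\partial_t\omega_i|\le Ce^{-(T_i-t)}$. So by the Cauchy--Schwarz inequality the path has length at most $C+C(\max_iT_i\cdot\sum_k\cD_k)^{1/2}$. Lemma~\ref{lem:D}(2) gives
\begin{equation}\label{eq:length}
\operatorname{length}\Theta_\alpha\le C_2\eps^{-1/2}\big(\sqrt{c-2E_\omega}+o(1)\big)\qquad\text{on }\cX_\alpha^c\cap\mathcal Z,
\end{equation}
where $C_2$ is independent of $\tau_-$ and $M$.

The set $\cX_\alpha^c$ is open, and $\mathcal Z$ has codimension $2k_-$ with normal coordinates $(b_1,b_2)$. Using the Thom isomorphism, we define $I(\alpha,c)\subset H_*(\cQ)$ as the image of
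\[
H_{*+2k_-}(\cX^c_\alpha,\cX^c_\alpha\cap\mathcal Y)\to H_{*+2k_-}(\cX^c_\alpha,\cX^c_\alpha\setminus\mathcal Z)\cong H_*(\cX^c_\alpha\cap\mathcal Z)\xrightarrow{\ \Theta_\alpha\ }H_*(\cQ).
\]
It increases with $c$. By excision, we may intersect all these spaces with $\{\max_i|b_i|<3\rho\}$. The first arrow and the Thom isomorphism are natural under maps that preserve $(b_1,b_2)$.

\subsection{Three properties of $I(\alpha,c)$}

\begin{lem}\label{lem:deform}
If $\cF_\alpha$ has no critical value in $[c',c]$, then $I(\alpha,c')=I(\alpha,c)$.
\end{lem}
\begin{proof}
Call the supremum of $-d\cF_\alpha$ over admissible vectors of norm at most one the slope. We claim that it is bounded below by a positive constant on $\cF_\alpha^{-1}[c',c]$. If it tends to zero along a sequence, then eventually $|b_i|<2\rho$ by \eqref{eq:exit}. So $E_\alpha(u)$ is bounded, and along a subsequence $p$, $\ell_i$ and $\varpi$ converge. The left side of \eqref{eq:EL} tends to zero in the dual norm. By the Palais--Smale condition for the limiting weighted functional, $u$ subconverges strongly. Every admissible vector at the limit is a limit of strictly inward vectors, and these extend to admissible fields nearby. So the limit is a critical point, a contradiction.

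At points with some $|b_i|\ge2\rho$ we use the unit radial field in $b_i$ as a local descent field. At the other points we use strictly inward descent fields supported in $\{\max|b_i|<2\rho\}$. A partition of unity gives a bounded, locally Lipschitz, admissible field. Along its flow $\cF_\alpha$ does not increase, and it decreases at a definite rate in $\cF_\alpha^{-1}[c',c]$. The flow exists for all positive times and maps $\mathcal Y$ into itself. So it deforms the pair $(\cX_\alpha^c,\cX_\alpha^c\cap\mathcal Y)$ into $(\cX_\alpha^{c'},\cX_\alpha^{c'}\cap\mathcal Y)$.
\end{proof}

\begin{lem}\label{lem:test}
There is $C_3$, independent of $\tau_-$ and $M$, with the following property. Let $\tau\in[\tau_-,\tau_+]$, and let $\zeta\in H_*(\cQ)$ be represented by a cycle in $\Omega$ of length at most $L$, where $L\ge1$. If
\[
C_3\eps L^2/\tau\le\delta/2\qquad\text{and}\qquad 2e^\tau E_\omega+C_3\eps L^2/\tau+o(1)<c,
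\]
then $\zeta\in I(\alpha,c)$. Here $o(1)\to0$ as $\alpha\to1$, uniformly in $L$ and $\zeta$.
\end{lem}
\begin{proof}
We may assume that the cycle consists of $(L+1)$-Lipschitz broken geodesics $\gamma$ with fixed break times. Fix frames $e_1,e_2$ at two points at distance $d$, with opposite orientations in a disc containing $B_1\cup B_2$. Put $\tau_i=\tau$, $R_i=1$ and $a_i=0$, and write $T=T_i$, $r=r_i$. For each $\gamma$ and $|b_1|,|b_2|\le3\rho$, define $u$ on $B_i$ as follows.
\begin{itemize}
\item For $t\ge\frac34T+1$, let $u=v_{s_i}(z/r)$.
\item On $[\frac34T,\frac34T+1]$, interpolate linearly to the constant $v_{s_i}(\infty)$ and apply $\Pi$.
\item On $[\frac12T,\frac34T]$, follow the short geodesic between $v_{s_i}(\infty)$ and $y_0$.
\item On $[\frac14T,\frac12T]$ in $B_1$, follow $\gamma$ as $t$ decreases.
\end{itemize}
Elsewhere on $\Sigma$ let $u=y_0$. The map $u\in W^{1,2\alpha}$ depends continuously on $(\gamma,b_1,b_2)$. It is null-homotopic if $\omega$ is. It is also null-homotopic if $N$ is simply connected, because the two bubbles have opposite orientations.

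We have $|du|\le C/r$, so $e_\alpha(u)\le\frac\alpha2f|du|^2\le\frac12(e^\tau+o(1))|du|^2$. The regions $\frac14T\le t\le\frac34T$ thus carry $\alpha$-energy at most $C_3\eps L^2/\tau$, and the interpolation regions carry $o(1)$. Also $\tilde u_i=v_{s_i}+o(1)$ in $L^2$. So the $i$-th bubble contributes at most $e^\tau(j(s_i)-E_\omega)+o(1)\le o(1)$ to $\cE_{k(i)}$, and $o(1)$ to the other $\cE_k$. Hence $\cE_k<\delta$ for all $k$, and
\[
\cF_\alpha(u,p)\le2e^\tau E_\omega+C_3\eps L^2/\tau+o(1)<c.
\]
The product of the given cycle with $\{|b_1|,|b_2|\le3\rho\}$ is therefore a relative cycle in $(\cX^c_\alpha,\cX^c_\alpha\cap\mathcal Y)$. Under the Thom isomorphism it corresponds, up to sign, to its slice $b_1=b_2=0$. On this slice, the path $\Theta_\alpha(u,p)$ is within $Ce^{-L_0}+CL/T$ of a fixed reparametrization of $\gamma$, and it has the same endpoints. Since $L_0$ is large and $L/T\to0$, the two families are homotopic.
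\end{proof}

\begin{lem}\label{lem:cont}
Let $c'<c$. If $\alpha,\alpha'$ lie in a given compact subinterval of the range of exponents under consideration, and $|\alpha-\alpha'|$ is small enough, then $I(\alpha,c')\subset I(\alpha',c)$.
\end{lem}
\begin{proof}
We work on $\cX_\alpha^{c'}\cap\{\max|b_i|<3\rho\}$. There $E_\alpha(u)\le\Lambda+1$, so the maps $u$ are uniformly H\"older continuous. Let $P_\vartheta$, $\vartheta\ge0$, be the heat semigroup of $(\Sigma,g)$. Then $P_\vartheta u\to u$ in $C^0$ as $\vartheta\to0$, uniformly in $u$. So $u^\vartheta=\Pi(P_\vartheta u)$ is defined for small $\vartheta$, and it is continuous in $(\vartheta,u)$ with values in $W^{1,2\alpha}$.

The Bochner formula gives $|dP_\vartheta u|\le e^{C\vartheta}P_\vartheta|du|$, and the norm of $d\Pi$ at $P_\vartheta u$ tends to $1$. By Jensen's inequality,
\[
\int\eta_ke_\alpha(u^\vartheta)\le\int(P_\vartheta\eta_k)e_\alpha(u)+o_\vartheta(1)=\int\eta_ke_\alpha(u)+o_\vartheta(1),
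\]
uniformly in $u$, $p$ and $\alpha$. The vectors $\ell_i$ change by $o_\vartheta(1)$. By the second line of \eqref{eq:F}, there is $\vartheta_0>0$ with $\cF_\alpha(u^\vartheta,p)<(c+c')/2$ for $0\le\vartheta\le\vartheta_0$.

The maps $u^{\vartheta_0}$ are uniformly bounded in $C^1$, and depend continuously on $u$ in that norm. So if $|\alpha-\alpha'|$ is small, then $\cF_{\alpha''}(u^{\vartheta_0},p)<c$ for all $\alpha''$ between $\alpha$ and $\alpha'$. Thus $(u,p)\mapsto(u^{\vartheta_0},p)$ maps into $\cX_{\alpha'}^c$ and preserves $(b_1,b_2)$. Varying first $\vartheta$ and then $\alpha''$ gives a homotopy on $\mathcal Z$ from $\Theta_\alpha(u,p)$ to $\Theta_{\alpha'}(u^{\vartheta_0},p)$. The lemma follows by naturality.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $c=2\mu^2E_\omega$, $\Lambda=c+1$ and $\tau_-=\frac12\log\mu$. By Proposition~\ref{prop:crit}, it suffices to find critical values of $\cF_\alpha$ that tend to $c$ along some sequence $\alpha\to1$.

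Suppose that there are none. Then there are $c'\in(2E_\omega,c)$ and $\alpha_0>1$ such that $\cF_\alpha$ has no critical value in $[c',c]$ for $1<\alpha<\alpha_0$. By Lemmas~\ref{lem:deform} and~\ref{lem:cont},
\[
I(\alpha,c)=I(\alpha,c')\subset I(\alpha',c)
\]
for nearby $\alpha$ and $\alpha'$, and symmetrically. So $I(\alpha,c)$ is locally constant in $\alpha$, and hence equal to a fixed subspace $I$ on $(1,\alpha_0)$.

Fix $m$ and let $\alpha\to1$. Lemma~\ref{lem:test}, with $\tau=\tau_-$ and $L=C_1m$, shows that $\zeta_m\in I$. This holds for every large $m$. On the other hand, \eqref{eq:length} for one fixed $\alpha$ shows that all classes in $I$ are represented by cycles of uniformly bounded length. This contradicts Lemma~\ref{lem:top}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Put $\Lambda=c+1$. This fixes $C_2$ and $C_3$. Choose successively $\tau>0$, $\gamma_0>0$, $c'\in(2E_\omega,c)$ and $\tau_-\in(0,\tau)$ such that
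\begin{gather*}
2e^\tau E_\omega<c,\qquad C_3C_1^2\gamma_0^2/\tau<\min\{\delta/2,\ c-2e^\tau E_\omega\},\\
C_2\sqrt{c'-2E_\omega}<\gamma_0/C_1,\qquad 2e^{2\tau_-}E_\omega<c'.
\end{gather*}
Let $m=\lfloor\gamma_0\eps^{-1/2}\rfloor$. For all $\alpha$ close to $1$, Lemma~\ref{lem:test} gives $\zeta_m\in I(\alpha,c)$, while \eqref{eq:length} and Lemma~\ref{lem:top} give $\zeta_m\notin I(\alpha,c')$. By Lemma~\ref{lem:deform}, $\cF_\alpha$ has a critical point $(u_\alpha,p_\alpha)$ with value in $[c',c]$. Proposition~\ref{prop:crit} applies to a subsequence of any sequence $\alpha\to1$. Hence $u_\alpha$ is $\alpha$-harmonic, with $E_\alpha(u_\alpha)=\cF_\alpha(u_\alpha,p_\alpha)$, for all $\alpha$ close to $1$, and it has the stated behavior.
\end{proof}

\section{Generic metrics and \texorpdfstring{$\alpha$}{alpha}-Yang--Mills--Higgs fields}\label{sec:gen}
Let $\mathcal O$ be the set of smooth metrics on $N$ that admit a nondegenerate minimal sphere. It is open, by the implicit function theorem for normal graphs and uniformization. The next lemma is a standard perturbation argument, compare \cite{White}.

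\begin{lem}\label{lem:pert}
A metric $h$ that admits an immersed minimal sphere $\omega$ lies in the closure of $\mathcal O$.
\end{lem}
\begin{proof}
Choose a point of the image at which the number of distinct germs of sheets is least. This number is one. Otherwise some nearby point would lie on one sheet but not on another, and would have fewer germs. So near this point the image is an embedded disc.

Let $\chi\ge0$ be a cut-off function supported near the point and positive at it. Put $h_t=\exp\big(2t\chi\dist^2(\cdot,\omega(S^2))\big)h$. The map $\omega$ remains minimal, with the same induced metric. Its second variation of area on a normal field $V$ increases by $4t\int(\chi\circ\omega)|V|^2$. By unique continuation, every eigenvalue of the Jacobi operator is strictly increasing in $t$. So $0$ is not an eigenvalue for small $t>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
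Let $n\ge4$. We use Moore's bumpy metric theorem (\cite{Moore1}, \cite[Thm.~5.1.1]{Moore2}), in the form stated in \cite[\S1]{MR}. It says that, for a residual set $\mathcal M$ of metrics, every nonconstant minimal two-sphere that is not a branched cover of one of smaller area is free of branch points. So a metric in $\mathcal M$ with a nonconstant harmonic sphere has an immersed one, and lies in $\overline{\mathcal O}$ by Lemma~\ref{lem:pert}.

If the universal cover is not contractible, every metric has a nonconstant harmonic sphere \cite{SU}. Then $\mathcal O$ is dense, and (1) follows from Theorem~\ref{thm:main}. In general, $\mathcal M\setminus\partial\mathcal O$ is residual, because $\mathcal O$ is open. A metric in this set either lies in $\mathcal O$, or has no nonconstant harmonic sphere. In the first case the energy identity fails. In the second, sequences of bounded $\alpha$-energy subconverge in $C^1$ by \cite{SU}, so it holds. This proves (2).

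Let $n=3$, and suppose that the universal cover is not contractible. By Lemma~\ref{lem:pert} it suffices to find an immersed minimal sphere for every metric. If $\pi_2(N)\ne0$, then by Meeks and Yau \cite{MY} there is a homotopically nontrivial sphere of least area, and it is an embedding or a double cover of an embedded projective plane. If $\pi_2(N)=0$, the universal cover is compact by the Hurewicz theorem, hence diffeomorphic to $S^3$ by Perelman's theorem. By the theorem of Simon and Smith \cite{Smith} it contains an embedded minimal sphere, which projects to an immersed one in $N$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ell}]
The equator $\{y=0\}$ of the ellipsoid is a totally geodesic unit two-sphere. Along it, the principal curvatures of the ellipsoid are $1$ in the tangent directions and $a^{-2}$ in the $y$-directions. So the Jacobi operator acts on each normal component as $\Delta_{S^2}+2a^{-2}$. Since $0<2a^{-2}<2$, it has no kernel. This proves (1).

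For (2), the subset $N=\{y'=0\}$ of the fiber is a three-dimensional ellipsoid as in (1). It is totally geodesic and pointwise fixed by $G$. So the maps $u_\alpha:\Sigma\to N$ of Theorem~\ref{thm:main} define sections $\phi_\alpha$ of the associated bundle, and $\nabla_{A'}\phi_\alpha=du_\alpha$ for every connection $A'$. Hence
\[
\mathcal L_\alpha(A',\phi_\alpha)=E_\alpha(u_\alpha)+\tfrac12\|F_{A'}\|_{L^2}^2,
\]
and the equation for the connection is the Yang--Mills equation. The Lie algebra of $G$ acts trivially on $TN$, and $N$ is totally geodesic. So the equation for the section is the $\alpha$-harmonic map equation for $u_\alpha$. Thus $(A,\phi_\alpha)$ is an $\alpha$-YMH field. By Theorem~\ref{thm:main}, its limiting energy exceeds the sum of the energies of the weak limit and the bubbles by $8\pi(\mu^2-1)>0$, and its oscillation on the necks does not tend to zero.
\end{proof}

\end{document}
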